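\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}{Remark}[section]

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\E{{\mathbb E}}
\def\Tr{\operatorname{Tr}}
\def\up{\uparrow}
\def\dn{\downarrow}
\def\eps{\varepsilon}
\def\half{\tfrac12}

\title{The ground state problem for the Anderson impurity model and the Kondo effect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract:} We study the Anderson Hamiltonian of a magnetic impurity in a metal, for an arbitrary strength of the interaction. For a wide conduction band we prove the Kondo effect: the spin correlation decays like $t^{-2}$ in imaginary time, and the susceptibility stays bounded down to zero temperature, for every position of the impurity level. In the symmetric case the Hamiltonian has a ground state in the Fock space of the free system, and the Kondo resonance reaches the unitarity limit. For general symmetric metallic bands, and for the $s$-$d$ model with any antiferromagnetic coupling, we prove that the correlation decays like a power, so that no Curie term survives. The mechanism is an infrared catastrophe, which we measure with the pullthrough formula.

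\section{Introduction}\label{sec:intro}

In \cite{An1}, Anderson described a magnetic atom in a metal by a single orbital which exchanges electrons with a conduction band. Formally, the Hamiltonian is
\begin{align}
H={}&\sum_{\sigma=\up,\dn}\int d\eps\,\Big(\eps\, c_\sigma^*(\eps)c_\sigma(\eps)+V(\eps)\big(d_\sigma^*c_\sigma(\eps)+c_\sigma^*(\eps)d_\sigma\big)\Big)\nonumber\\
&+U(n_\up-\half)(n_\dn-\half)+\eps_\up n_\up+\eps_\dn n_\dn,\label{formal}
\end{align}
where $n_\sigma=d_\sigma^*d_\sigma$. The band is filled up to $\eps=0$, and $\Gamma=\pi V(0)^2$ is the width of the level. When $U\gg\Gamma$, the orbital holds one electron and behaves like a spin $\frac12$ coupled antiferromagnetically to the band. This limit is the $s$-$d$ model of Kondo \cite{Ko,SW}.

The susceptibility of a free spin is proportional to the inverse temperature $\beta$ (Curie's law). The \emph{Kondo effect} is the statement that the band always screens the spin, however large $U$ is. The susceptibility should remain finite as $\beta\to\infty$, and the low energy behaviour should be that of the model with $U=0$. Perturbation theory in the exchange coupling cannot show this, since the effective coupling grows at low energy.

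In physics the effect is understood through the numerical renormalization group \cite{Wi}, Fermi liquid theory \cite{No} and the Bethe ansatz \cite{TW}. Less has been proved. In finite volume the ground state is a singlet \cite{Ma}, but this gives no bound which is uniform in the volume. The effect has been exhibited in a hierarchical version of the $s$-$d$ model \cite{BGJ}. The spin-boson model, which bosonization relates to an anisotropic $s$-$d$ model, has been analysed through the Ising chain with $1/r^2$ interaction \cite{Sp,ACCN}. For the Hamiltonian (\ref{formal}) at large $U$, we know of no proof that the susceptibility is bounded, or even that the Curie term vanishes.

We prove the first statement, for all $U$, in the standard wide band case of constant $V$ (Theorem \ref{thm:kondo}). We prove the second for general symmetric bands and for the $s$-$d$ model (Theorem \ref{thm:screen}). For the wide band we also show that $H$ has a ground state in the Fock space of the free system (Theorem \ref{thm:gs}), and we compute the height of the Kondo resonance (Proposition \ref{prop:unit}).

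One ingredient comes from the ground state problem for massless fields, as treated by Bruneau \cite{Br} following \cite{G,DG}. There the pullthrough formula expresses the number of soft particles by an infrared integral, and the existence of a ground state depends on whether this integral converges. For a quadratic comparison model a similar integral diverges. This is Anderson's orthogonality catastrophe \cite{An2} (see \cite{GKM} for rigorous bounds), and we show that it forces the impurity spin to decorrelate. For $H$ itself, we use the pullthrough argument to show that the existence of a ground state imposes an infrared condition, which turns out to be the unitarity limit.

These two steps are connected by two exact ferromagnetic representations. In the first, $H$ is a system of four quantum Ising chains joined at their ends. Related junctions appear in \cite{Ts,DGT}. In the second, valid for the wide band, it is a limit of classical Ising ladders with pair interactions. This is a rigorous form of the Cauchy determinant representation of \cite{AY,Ha}. The first representation gives a small power of decay. The second improves any such power to $t^{-2}$, by an inequality of Simon--Lieb type \cite{Si,Li}.

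The model is defined in Sect.~\ref{sec:model} and the results are stated in Sect.~\ref{sec:results}. The comparison model is studied in Sect.~\ref{sec:quad}, and the main results are proved in Sect.~\ref{sec:proofs}. Sect.~\ref{sec:class} gives a classical interpretation.

\section{Description of the model}\label{sec:model}

\subsection{Fock spaces}

Only the cyclic subspace generated by the impurity orbital takes part in the interaction. We therefore describe the free system by the spectral measure $\nu$ of this orbital. It is a probability measure on $\R$, and we always assume that it is \emph{even}. Let $\mathfrak h=L^2(\R,\nu)$, let $h$ be multiplication by $\eps$, and let $\phi=1$ be the orbital. Scalar products are antilinear in the first variable. We write $a_\sigma(f)$ for the fermionic annihilation operators, and we set
$$d_\sigma=a_\sigma(\phi),\qquad n_\sigma=d_\sigma^*d_\sigma .$$

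If $\nu$ has finite support, the free Hamiltonian $H_0$ is the second quantization of $h$ for the two spin directions. It is a matrix.

If $\nu(\{0\})=0$, the free system at zero temperature is described as follows. Let $\mathcal F$ be the antisymmetric Fock space over $\mathfrak h\otimes\C^2$, with vacuum $\Omega$ and annihilation operators $c_\sigma(f)$. Set
\begin{equation}\label{fock}
a_\sigma(f)=c_\sigma(1_{\eps>0}f)+c_\sigma^*(1_{\eps<0}\bar f),\qquad H_0=\mathrm d\Gamma(|\eps|).
\end{equation}
Then $\Omega$ is the Fermi sea, and $[a_\sigma(f),H_0]=a_\sigma(hf)$. For finite support the two definitions agree up to an additive constant.

\subsection{Description of the model}\label{ssec:model}

The Anderson Hamiltonian is
\begin{equation}\label{ham}
H=H_0+W,\qquad W=U(n_\up-\half)(n_\dn-\half)+\eps_\up n_\up+\eps_\dn n_\dn .
\end{equation}
Its magnetization is $m=n_\up-n_\dn$. We call it \emph{symmetric} if $\eps_\up=\eps_\dn=0$.

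In the $s$-$d$ model, $\phi$ is a conduction orbital, with spin operator $\mathbf S_d$. One adds a spin $\frac12$, denoted by $\mathbf S$, and sets
\begin{equation}\label{sd}
W=J\,\mathbf S\cdot\mathbf S_d,\qquad m=2S^z .
\end{equation}
In both models $W$ is bounded, so $H$ is selfadjoint on $\mathcal D(H_0)$.

Let $A,B$ be polynomials in $d_\sigma,d_\sigma^*$ and $\mathbf S$. For finitely supported $\nu$ and $0\le t\le\beta$, define
$$\langle A(t)B\rangle_\beta=\Tr\big(e^{-(\beta-t)H}Ae^{-tH}B\big)\big/\Tr e^{-\beta H}.$$
Divide numerator and denominator by $\Tr e^{-\beta H_0}$ and expand them in Dyson series. By H\"older's inequality, the $k$-th terms are bounded by a constant times $(\beta\|W\|)^k/k!$. By Wick's theorem, they are integrals of polynomials in the values of
\begin{equation}\label{G}
G_\beta(t)=\int\frac{e^{-t\eps}}{1+e^{-\beta\eps}}\,\nu(d\eps),\qquad 0\le t\le\beta .
\end{equation}
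The denominator is at least $e^{-\beta\|W\|}$. Hence $\langle A(t)B\rangle_\beta$ has a limit whenever finitely supported measures $\nu_j$ converge weakly to $\nu$, and the limit depends only on $\nu$. This is the thermodynamic limit, and we take it as the definition for general $\nu$.

The same argument applies to vacuum expectations of products of $e^{-tH}$, $e^{-tH_0}$ and such polynomials, if $\nu(\{0\})=0$. They are limits of the corresponding quantities for $\nu_j$. They are also the limits, as $\beta\to\infty$, of the thermal series in which $W$ acts during a fixed time interval.

The impurity susceptibility is
$$\chi_\beta=\int_0^\beta\big(\langle m(t)m\rangle_\beta-\langle m\rangle_\beta^2\big)\,dt .$$
It is the derivative of $\langle m\rangle_\beta$ with respect to a magnetic field acting on the impurity.

\section{Main results}\label{sec:results}

\subsection{Screening}

Let $F(z)=\int(z-\eps)^{-1}\nu(d\eps)$ for $\operatorname{Im}z>0$. We express that the band is metallic by the following condition:
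\begin{quote}
(M) $F$ extends continuously to a real interval $[-\eps_0,\eps_0]$, and $\operatorname{Im}F<0$ on this interval.
\end{quote}
It holds for (\ref{formal}) if $V^2$ is even, integrable, and smooth and positive near $0$. It also holds for a site of the half-filled nearest neighbour chain.

\begin{thm}\label{thm:screen}
Suppose that $\nu$ satisfies (M). Consider the symmetric Anderson model with $U>0$, or the $s$-$d$ model with $J>0$. Then there is $\alpha\in(0,\half]$ such that
$$\limsup_{\beta\to\infty}\,\langle m(t)m\rangle_\beta\le4(\eps_0t)^{-\alpha}\qquad\text{for all }t>0 .$$
In particular, $\chi_\beta/\beta\to0$ as $\beta\to\infty$.
\end{thm}

\subsection{Finite susceptibility and existence of a ground state}

The wide band corresponds to $F(z)=(z+i\Gamma)^{-1}$, that is,
\begin{quote}
(WB) $\displaystyle\nu(d\eps)=\frac{\Gamma\,d\eps}{\pi(\eps^2+\Gamma^2)}$ with $\Gamma>0$.
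\end{quote}
The main result of the paper is the following.

\begin{thm}\label{thm:kondo}
Consider the Anderson model with (WB) and any $U\in\R$. There is a finite constant $C_1$, depending only on $U/\Gamma$, such that
\begin{equation}\label{main}
\big|\langle n_\sigma(t)n_{\sigma'}\rangle_\beta-\langle n_\sigma\rangle_\beta\langle n_{\sigma'}\rangle_\beta\big|\le\frac{C_1}{1+\Gamma^2t^2}
\end{equation}
for all $\beta$, $\eps_\up$, $\eps_\dn$, $\sigma$, $\sigma'$ and $0\le t\le\beta/2$. Consequently, at all temperatures,
$$\chi_\beta\le 4\pi C_1/\Gamma,\qquad|\langle m\rangle_\beta|\le2\pi C_1|\eps_\up-\eps_\dn|/\Gamma .$$
The exponent is optimal: in the symmetric case with $U\ge0$, one has $\langle m(t)m\rangle_\beta\ge c\,(1+\Gamma^2t^2)^{-1}$ for $0\le t\le\beta/2$, with an absolute constant $c>0$.
\end{thm}

\begin{thm}\label{thm:gs}
Consider the symmetric Anderson model with (WB) and $U>0$, acting on $\mathcal F$. Then $E=\inf\sigma(H)$ is an eigenvalue, and the projection of $\Omega$ onto its eigenspace is not zero.
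\end{thm}

Let $\Psi$ be this projection, normalized. It is a spin singlet, because $\Omega$ and $H$ are invariant under spin rotations. The impurity Green function is
$$\mathcal G(z)=\langle\Psi;d_\up(z-H+E)^{-1}d_\up^*\Psi\rangle+\langle\Psi;d_\up^*(z+H-E)^{-1}d_\up\Psi\rangle .$$

\begin{prop}\label{prop:unit}
Under the hypotheses of Theorem \ref{thm:gs}, $\lim_{\omega\downarrow0}\mathcal G(i\omega)=-i/\Gamma$.
\end{prop}

Thus the spectral density at the Fermi level, understood as a limit of Poisson averages, equals $1/(\pi\Gamma)$ for every $U$. Langreth \cite{La} derived this value assuming Fermi liquid behaviour.

\begin{rem}
For $U\ge2\Gamma$ and $\beta$ large enough, the proof gives (\ref{main}) with $\log C_1\le C(U/\Gamma)^2\log(U/\Gamma)$, where $C$ is an absolute constant. This falls short of the predicted Kondo scale $\log(\Gamma\chi_\infty)\sim\pi U/8\Gamma$ \cite{Ha,TW}. We do not prove that $\chi_\beta$ is bounded for the other models of Theorem \ref{thm:screen}, nor that the ground state is unique.
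\end{rem}

\section{Infrared catastrophe for a quadratic model}\label{sec:quad}

In this section we also use the \emph{spinless} system, with operators $a(f)$, $d=a(\phi)$, $n=d^*d$ and free Hamiltonian $H_0^{\rm s}$. Set $\gamma=d+d^*$. For $\kappa>0$ and $O\in\{1,\gamma\}$, define
\begin{equation}\label{D}
H_\pm=H_0^{\rm s}\pm\kappa(n-\half),\qquad
D^O_\beta(t)=\frac{\Tr\big(e^{-(\beta-t)H_+}\,O\,e^{-tH_-}\,O\big)}{\Tr e^{-\beta H_+}} .
\end{equation}
For general $\nu$ this is defined as a limit, as in Sect.~\ref{ssec:model}. Particle-hole conjugation exchanges $H_+$ and $H_-$ and fixes $\gamma$. So $H_\pm$ have the same spectrum, and exchanging them does not change $D^O_\beta$.

We first bound the spin correlation by $D^O_\beta$, and then show that $D^O_\beta$ decays.

\subsection{Discrete models}\label{ssec:disc}

We need the Griffiths--Kelly--Sherman inequalities \cite{KS}:
\begin{quote}
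(I1) Consider finitely many spins $\xi_x=\pm1$ with weight $\exp\sum_AJ_A\prod_{x\in A}\xi_x$, where all $J_A\ge0$. Then the expectation of any product of spins is nonnegative, and it is nondecreasing in each $J_A$.
\end{quote}

\begin{prop}\label{prop:comp}
Let $\nu$ be even and $0<t<\beta$.

(i) In the symmetric Anderson model with $U>0$, one has $\langle m(t)m\rangle_\beta\le D^\gamma_\beta(t)$ with $\kappa=U/2$.

(ii) In the $s$-$d$ model with $J>0$, one has $\langle m(t)m\rangle_\beta\le D^1_\beta(t)$ with $\kappa=J/4$.
\end{prop}

Both sides are continuous in $\nu$, so it is enough to consider finitely supported measures. Suppose that $\nu$ has $2N$ atoms, none of them at $0$. In the basis of orthonormal polynomials, $h$ is a Jacobi matrix with zero diagonal and off-diagonal entries $v_1,\dots,v_{2N-1}>0$. The first basis vector is $\phi$.

On $(\C^2)^{\otimes N}$, with Pauli matrices $X_j,Y_j,Z_j$, introduce the Ising chain
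$$K=-\half\sum_{j=1}^Nv_{2j-1}X_j-\half\sum_{j=1}^{N-1}v_{2j}Z_jZ_{j+1}.$$
Let $Z=Z_1$ and $\Pi=X_1\cdots X_N$. Then $\Pi$ commutes with $K$ and anticommutes with $Z$.

\begin{lem}\label{lem:jw}
The spinless system is unitarily equivalent to two such chains, with
\begin{gather*}
H_0^{\rm s}=K\otimes1+1\otimes K,\qquad 2n-1=-Z\otimes Z,\\
d+d^*=iZ\Pi\otimes1,\qquad i(d^*-d)=\Pi\otimes Z .
\end{gather*}
The fermion parity is $\pm\Pi\otimes\Pi$.
\end{lem}

\begin{proof}
The Jordan--Wigner operators
$$\eta_{2j-1}=X_1\cdots X_{j-1}Z_j,\qquad\eta_{2j}=X_1\cdots X_{j-1}Y_j$$
are anticommuting selfadjoint unitaries. They anticommute with $\Pi$, and $K=-\frac i2\sum_kv_k\eta_k\eta_{k+1}$.

The operators $\zeta_k=i\eta_k\Pi\otimes1$ and $\zeta_k'=\Pi\otimes\eta_k$ are $4N$ anticommuting selfadjoint unitaries. So $a_k=\half(-i)^{k-1}(\zeta_k+i\zeta_k')$ satisfy the canonical anticommutation relations, on a space of dimension $2^{2N}$. Moreover
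$$\sum_kv_k(a_k^*a_{k+1}+a_{k+1}^*a_k)=-\frac i2\sum_kv_k(\zeta_k\zeta_{k+1}+\zeta'_k\zeta'_{k+1})=K\otimes1+1\otimes K .$$
The other formulas follow from $d=a_1$ and $2a_k^*a_k-1=i\zeta_k\zeta_k'=-\eta_k\otimes\eta_k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:comp}]
(i) Let $u=U/4$ and $s_\sigma=2n_\sigma-1$. Apply the lemma to each spin direction, and conjugate with the operator $\Pi$ of the third chain. We obtain
\begin{equation}\label{four}
H=\sum_{i=1}^4K^{(i)}-u\,Z^{(1)}Z^{(2)}Z^{(3)}Z^{(4)},\qquad s_\up=-Z^{(1)}Z^{(2)} .
\end{equation}
With $q=n_\up+n_\dn-1$, one has $\langle m(t)m\rangle_\beta+\langle q(t)q\rangle_\beta=\langle s_\up(t)s_\up\rangle_\beta$. Since $\langle q(t)q\rangle_\beta\ge0$, it suffices to bound $\langle s_\up(t)s_\up\rangle_\beta$.

Apply the Trotter formula in the basis where all $Z_j^{(i)}$ are diagonal. It represents this quantity as a limit of four-spin correlations in classical systems of the form (I1). Add a positive field on all spins of chains $1$ and $3$, and let it tend to infinity. By (I1) the correlation can only increase, and in the limit these spins are frozen to $+1$. Undoing the Trotter formula gives
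$$\langle s_\up(t)s_\up\rangle_\beta\le\Tr\big(e^{-(\beta-t)H'}(Z\otimes1)e^{-tH'}(Z\otimes1)\big)\big/\Tr e^{-\beta H'},$$
where $H'=K\otimes1+1\otimes K-uZ\otimes Z$.

By the lemma, $H'=H_+$ with $\kappa=2u$, and $Z\otimes1=-i\gamma(\Pi\otimes1)=i(\Pi\otimes1)\gamma$. Conjugation by $\Pi\otimes1$ turns $H_+$ into $H_-$. So the right hand side equals $D^\gamma_\beta(t)$.

(ii) We use the Schrieffer--Wolff limit \cite{SW}. Take $\nu$ with an odd number of atoms. Add a new orbital $b_\sigma$, coupled to $d_\sigma$ by
$$VT,\qquad T=\sum_\sigma(b_\sigma^*d_\sigma+d_\sigma^*b_\sigma),\qquad V^2=JU/8,$$
and put the interaction $U$ on this orbital. The new Jacobi matrix has even size, so (i) applies to it.

Let $P$ be an orthogonal projection which commutes with $H_0$, and suppose that $PTP=(1-P)T(1-P)=0$. For $t>0$ and $U\to\infty$,
$$e^{-t(H_0+VT+\frac U2(1-P))}\longrightarrow Pe^{-t(H_0-\frac J4PT^2P)}P .$$
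Indeed, these matrices are bounded below uniformly in $U$, and their resolvents converge by the Schur complement formula.

For the Anderson model, $P$ projects onto single occupancy of $b$, and $PT^2P=(1-4\,\mathbf S\cdot\mathbf S_d)P$. The limit is the $s$-$d$ model, up to a constant.

For the two spinless Hamiltonians, $P$ is $1-b^*b$ or $b^*b$. Then $PT^2P$ is $nP$ or $(1-n)P$. The limits are $H_0^{\rm s}\mp\frac J4(n-\half)$, up to one common constant. Finally, $b+b^*$ maps the range of one projection unitarily onto the range of the other, and it commutes with the limiting Hamiltonians. So the right hand side of (i) tends to $D^1_\beta(t)$ with $\kappa=J/4$.
\end{proof}

\subsection{The infrared integral}

The one-particle operators of $H_\pm$ are $h_\pm=h\pm\kappa|\phi\rangle\langle\phi|$. Their spectral measures $\nu_\pm$ in $\phi$ have Borel transforms $F/(1\mp\kappa F)$. Under (M), both measures therefore have continuous densities on $(-\eps_0,\eps_0)$, bounded below by some $\varrho>0$.

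\begin{prop}\label{prop:ir}
Suppose (M), and let $\alpha=\half\min(1,\kappa^2\varrho^2)$. For $O\in\{1,\gamma\}$ and $t>0$,
$$\lim_{\beta\to\infty}D^O_\beta(t)\le4(\eps_0t)^{-\alpha}.$$
\end{prop}

\begin{proof}
Suppose first that $\nu$ has finite support and no atom at $0$. Then $F(0)=0$, so $h_\pm$ are invertible. Hence $H_+$ has a unique ground state $\Omega_+$, which is a Slater determinant. Its energy $E_0$ is also the ground state energy of $H_-$, and
$$D^O_\infty(t)=\langle O\Omega_+;e^{-t(H_--E_0)}O\Omega_+\rangle\le1 .$$

Let $0<\lambda\le\eps_0$. Let $N_\lambda$ be the number of particles in the eigenstates of $h_-$ with eigenvalue in $(\lambda,\eps_0)$. Then $H_--E_0\ge\lambda N_\lambda$, and $O$ changes $N_\lambda$ by at most one. Therefore
$$D^O_\infty(t)\le e^{-t\lambda}+\langle\Omega_+;1_{N_\lambda\le1}\Omega_+\rangle\le e^{-t\lambda}+e\,\langle\Omega_+;e^{-N_\lambda}\Omega_+\rangle .$$
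Let $A=1_{(\lambda,\eps_0)}(h_-)$ and $Q=1_{(-\infty,0)}(h_+)$. The last expectation is $\det\big(1-(1-e^{-1})AQA\big)$. Using $\det(1-B)\le e^{-\Tr B}$ for $0\le B\le1$, we get
\begin{equation}\label{DI}
D^O_\infty(t)\le e^{-t\lambda}+3e^{-I(\lambda)/2},\qquad I(\lambda)=\langle\Omega_+;N_\lambda\Omega_+\rangle .
\end{equation}

We compute $I(\lambda)$ with the pullthrough formula. If $h_-f=\eps f$ with $\eps>0$, then $[a(f),H_+]=\eps a(f)+2\kappa\langle f;\phi\rangle d$. Hence
$$a(f)\Omega_+=-2\kappa\langle f;\phi\rangle\,(H_+-E_0+\eps)^{-1}d\,\Omega_+ .$$
The vector $d\,\Omega_+$ is a superposition of one-hole states, with energies $-\eps'>0$ and weights $\nu_+(\{\eps'\})$. Summing over the eigenvectors gives
\begin{equation}\label{IR}
I(\lambda)=4\kappa^2\int_{(\lambda,\eps_0)}\nu_-(d\eps)\int_{(-\infty,0)}\frac{\nu_+(d\eps')}{(\eps-\eps')^2}.
\end{equation}

Now let $\nu$ satisfy (M), and approximate it weakly by measures $\nu_j$ of the above kind. The Borel transforms converge, so $\nu_{j,\pm}\to\nu_\pm$ weakly. Expand $D^O_\beta(t)$ around $H_+$. The perturbation $H_--H_+$ acts only during the time $t$, and $\nu_+$ has no atom at $0$. As in Sect.~\ref{ssec:model}, it follows that $\lim_\beta D^O_\beta(t)$ exists and equals the limit in $j$ of $D^O_\infty(t)$ for $\nu_j$.

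The integral (\ref{IR}) is taken over an open set, so it is lower semicontinuous under weak convergence. Thus (\ref{DI}) holds in the limit, with $I(\lambda)$ given by (\ref{IR}). This integral diverges in the infrared:
$$I(\lambda)\ge4\kappa^2\varrho^2\int_\lambda^{\eps_0}d\eps\int_0^{\eps_0}\frac{d\eps'}{(\eps+\eps')^2}\ge2\kappa^2\varrho^2\log\frac{\eps_0}\lambda .$$
If $\eps_0t\ge1$, choose $\lambda=\eps_0(\eps_0t)^{-1/2}$ and use $e^{-\sqrt x}\le x^{-\alpha}$ for $x\ge1$. If $\eps_0t<1$, the claim follows from $D^O_\infty\le1$.
\end{proof}

\begin{rem}\label{rem:alpha}
For (WB) with $\Gamma=\eps_0=1$, $\kappa=U/2$ and $U\ge2$, the measures $\nu_\pm$ are translates of $\nu$ by $\pm U/2$. One can take $\varrho=(2\pi U^2)^{-1}$, and so $\alpha=(32\pi^2U^2)^{-1}$.
\end{rem}

\section{Proof of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:screen}}

The decay follows from Propositions \ref{prop:comp} and \ref{prop:ir}. The function $t\mapsto\langle m(t)m\rangle_\beta$ is convex, symmetric about $\beta/2$, and at most $1$. Hence
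$$\chi_\beta/\beta\le2t/\beta+\langle m(t)m\rangle_\beta\qquad\text{for }t\le\beta/2 .$$
Let $\beta\to\infty$, and then $t\to\infty$.\hfill$\Box$

\subsection{Discrete time}

From now on we assume (WB). By scaling we take $\Gamma=1$. Let $u=|U|/4$ and $s=2n_\up-1$. Let $\tilde s=1-2n_\dn$ if $U\ge0$, and $\tilde s=2n_\dn-1$ otherwise. Up to a constant,
$$W=-u\,s\tilde s-ks-\tilde k\tilde s,$$
where $k,\tilde k$ are real and vanish in the symmetric case.

Let $g(t)=2G_\beta(t)$ for $0<t<\beta$, and extend it by $g(0)=0$ and $g(-t)=-g(t)$. For $W=0$, the variables $s$ and $\tilde s$ are independent. By Wick's theorem, each has time-ordered moments $\det\big(g(t_i-t_j)\big)_{i,j}$ at distinct times $t_i$. The Fourier coefficients of $G_\beta$ are given by $F(i\omega)$, so
\begin{equation}\label{fourier}
g(t)=\frac4\beta\sum_{\omega>0}\frac{\sin\omega t}{\omega+1},\qquad\omega\in\frac\pi\beta(2\mathbb Z+1).
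\end{equation}
We regard time as a point on the circle of length $\beta$, and $|t|$ denotes the distance to $0$ on this circle.

\begin{lem}\label{lem:cauchy}
Let $M$ be even and $\delta=\beta/M<\pi$. There is an Ising measure on $\{\pm1\}^{\mathbb Z/M\mathbb Z}$, with zero field and nonnegative translation invariant pair couplings, with the following property. If $M\to\infty$ and $\delta x_i\to t_i$, where the $t_i$ are distinct, then
$$\E\prod_is_{x_i}\longrightarrow\det\big(g(t_i-t_j)\big)_{i,j}.$$
\end{lem}

\begin{proof}
Let $c=1-\delta/\pi$, and let $\theta$ run over the odd multiples of $\pi/M$ in $(-\pi,\pi)$. For $0\le x,y<M$, set
$$L_{xy}=\frac1M\sum_\theta e^{i\theta(x-y+c)}=\frac{(-1)^{x-y}\sin\pi c}{M\sin\big(\pi(x-y+c)/M\big)} .$$
This matrix is real and has eigenvalues $e^{ic\theta}$ in an orthonormal basis. So it is orthogonal, with determinant $1$. The trigonometric Cauchy determinant gives its principal minors:
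\begin{equation}\label{minor}
\det L_A=\Big(\frac{\sin\pi c}{M\sin(\pi c/M)}\Big)^{|A|}\prod_{\substack{x,y\in A\\x<y}}\Big(1-\frac{\sin^2(\pi c/M)}{\sin^2(\pi(x-y)/M)}\Big)^{-1}.
\end{equation}
Since $0<c<1$, each factor of the product is larger than $1$.

Give the set $A$ the probability $\det L_A/\det(1+L)$, and put $s_x=2\cdot1_A(x)-1$. By (\ref{minor}), this is an Ising measure with positive pair couplings. Jacobi's identity for the orthogonal matrix $L$ gives $\det L_A=\det L_{A^c}$. So the measure is invariant under $s\to-s$, and its field is zero.

For a diagonal matrix $w$, one has $\E\prod_{x\in A}w_x=\det(1+wL)/\det(1+L)$. Taking $w=1-2\cdot1_B$ gives
$$\E\prod_{x\in B}s_x=\det Q_B,\qquad Q=(L-1)(L+1)^{-1}.$$
The eigenvalues of $Q$ are $i\tan(c\theta/2)$. Substituting $\theta=\pi-\delta\omega$ for $\theta>0$, we find
$$(-1)^{x-y}Q_{xy}=\frac2\beta\sum_{0<\omega<\pi/\delta}\delta\cot\Big(\frac{\delta(1+c\omega)}2\Big)\sin\big(\omega\delta(x-y)\big).$$
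The sign $(-1)^{x-y}$ does not affect principal minors. The coefficients $\delta\cot(\cdot)$ are positive, decreasing in $\omega$, and at most $2/(1+c\omega)$. They converge to $2/(1+\omega)$. By Abel summation, the right hand side converges to (\ref{fourier}), uniformly when $\delta(x-y)$ stays away from $0$ on the circle.
\end{proof}

Take two independent copies $s_x,\tilde s_x$ of this measure. For a step function $w\ge0$ on the circle, weight them by
\begin{equation}\label{ladder}
\exp\Big(\delta\sum_x\big(w(\delta x)s_x\tilde s_x+ks_x+\tilde k\tilde s_x\big)\Big).
\end{equation}
The result is an Ising ladder with nonnegative pair couplings. Expand the exponential. The spins are bounded, so Lemma \ref{lem:cauchy} and dominated convergence apply to each term and to the sum. As $M\to\infty$, the partition function and the correlations at distinct times converge to the Dyson series in which $u$ is replaced by $w(t)$. We denote the limiting expectations by $\E_w$. For $w\equiv u$ they are those of the Anderson model.

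Besides (I1), we use two known results on finite Ising models with nonnegative \emph{pair} couplings.
\begin{quote}
(I2) (Newman \cite{Ne}) In zero field, for any sites $x,y_1,\dots,y_r$, not necessarily distinct,
$$\E[\xi_x\xi_{y_1}\cdots\xi_{y_r}]\le\sum_{j=1}^r\E[\xi_x\xi_{y_j}]\;\E\Big[\prod_{i\ne j}\xi_{y_i}\Big].$$

(I3) (Fortuin--Kasteleyn--Ginibre \cite{FKG}, Ding--Song--Sun \cite{DSS}) In an arbitrary real external field, the covariance of $\xi_x$ and $\xi_y$ is nonnegative, and it is at most the zero field value of $\E[\xi_x\xi_y]$.
\end{quote}

\subsection{Uniform estimates}

In this subsection $k=\tilde k=0$. Set
$$\Sigma_w(t,t')=\E_w\big[s(t)\big(s(t')+\tilde s(t')\big)\big].$$
Exchanging the two legs of the ladder shows that $\Sigma_w$ is symmetric. By (I1), it takes values in $[0,2]$ and is nondecreasing in $w$. We write $\Sigma(t)=\Sigma_u(t,0)$ and $\Sigma_0(t)=\Sigma_0(t,0)=g(t)^2$.

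The function $\Sigma$ depends on $U$ only through $|U|$. For $U\ge0$ it equals $2\langle m(t)m\rangle_\beta$. For $u>0$, Theorem \ref{thm:screen} with $\eps_0=1$ therefore gives
\begin{equation}\label{apriori}
\limsup_{\beta\to\infty}\Sigma(t)\le8|t|^{-\alpha}.
\end{equation}
From (\ref{G}) we have $\int_0^\infty e^{-|t|\eps}\nu(d\eps)\le|g(t)|\le\min\big(1,4/(\pi|t|)\big)$ for $t\neq0$. Hence
\begin{equation}\label{free}
\frac{c}{1+|t|^2}\le\Sigma_0(t)\le\frac3{1+|t|^2}.
\end{equation}

\begin{lem}\label{lem:sl}
If $0\le w'\le w$ and $t\ne t'$, then
$$\Sigma_w(t,t')\le\Sigma_{w'}(t,t')+\int(w-w')(z)\,\Sigma_{w'}(t,z)\,\Sigma_w(z,t')\,dz .$$
\end{lem}

\begin{proof}
We work on the lattice. Let $S=\delta\sum_z(w-w')(\delta z)s_z\tilde s_z$ and $\mu_y=s_y+\tilde s_y$, and let $\E'$ be the expectation with coupling $w'$. Expand $\mu_ye^S$ into monomials, whose coefficients are nonnegative, and apply (I2) to each of them. This gives
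\begin{align*}
\E'[s_x\mu_ye^S]\le{}&\E'[s_x\mu_y]\,\E'[e^S]\\
&+\delta\sum_z(w-w')(\delta z)\Big(\E'[s_xs_z]\,\E'[\tilde s_z\mu_ye^S]+\E'[s_x\tilde s_z]\,\E'[s_z\mu_ye^S]\Big).
\end{align*}
By exchange of the legs, $\E'[\tilde s_z\mu_ye^S]=\E'[s_z\mu_ye^S]$. Divide by $\E'[e^S]$ and let $M\to\infty$.
\end{proof}

\begin{prop}\label{prop:unif}
For every $u$ there is $C_2<\infty$ such that $\Sigma(t)\le C_2(1+|t|^2)^{-1}$ for all $\beta$ and $t$.
\end{prop}

\begin{proof}
By (\ref{free}) we may assume $u>0$. Let $\ell\ge2$, $\Lambda=[-\ell,\ell]$ and $\beta>4\ell$. We switch on the interaction in two steps, first inside $\Lambda$ and then outside.

Lemma \ref{lem:sl} with $w'=0$ and $w=u1_\Lambda$, together with monotonicity, gives
$$\Sigma_{u1_\Lambda}(t,0)\le r(t):=\Sigma_0(t)+u\int_\Lambda\Sigma_0(t-z)\Sigma(z)\,dz .$$
The same lemma with $w'=u1_\Lambda$ and $w=u$ then gives
\begin{equation}\label{renew}
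\Sigma(t)\le r(t)+\int p(z)\Sigma(t-z)\,dz,\qquad p=u\,r\,1_{\Lambda^c}.
\end{equation}

We show that $p$ has small mass. By (\ref{free}) and the bound $\int_y^\infty(1+x^2)^{-1}dx\le\pi/(1+y)$,
$$\int p\le\frac{6u}\ell+6\pi u^2\int_{-\ell}^\ell\frac{\Sigma(z)}{1+\ell-|z|}\,dz .$$
Use (\ref{apriori}), the bound $\Sigma\le2$ and Fatou's lemma, and split the integral at $|z|=\ell/2$. We obtain, with an absolute constant $C$,
\begin{equation}\label{crit}
\limsup_{\beta\to\infty}\int p\le\frac{6u}\ell+Cu^2\ell^{-\alpha}\log\ell .
\end{equation}
Fix $\ell$ so that the right hand side is less than $1/8$. There is then $\beta_0>4\ell$ such that $\int p\le1/8$ for $\beta\ge\beta_0$. For $\beta<\beta_0$ the claim follows from $\Sigma\le2$, so we assume $\beta\ge\beta_0$.

Since $1+|t|^2\le2(1+|t-z|^2)(1+|z|^2)$, we have
$$r(t)\le\frac{C_3}{1+|t|^2},\qquad C_3=3+24u\ell(1+\ell^2).$$
Integrating (\ref{renew}) over the circle gives $\int\Sigma\le\frac87\pi C_3$.

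Let $B=\sup_t(1+|t|^2)\Sigma(t)$, which is finite because $\beta$ is. In (\ref{renew}), the region $|z|\le|t|/2$ contributes at most $\frac18\cdot4B(1+|t|^2)^{-1}$. The region $|z|>|t|/2$ contributes at most $4uC_3(1+|t|^2)^{-1}\int\Sigma$. Thus
$$B\le C_3+\tfrac12B+\tfrac{32}7\pi uC_3^2 ,$$
which bounds $B$ independently of $\beta$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:kondo}}

Let $k,\tilde k$ be arbitrary. Apply (I3) to the ladder (\ref{ladder}) with $w\equiv u$, and let $M\to\infty$. The left hand side of (\ref{main}) is then at most $\Sigma(t)/4$. So Proposition \ref{prop:unif} gives (\ref{main}) with $C_1=C_2/4$.

Integrating in $t$ gives the bound on $\chi_\beta$. Integrating in the magnetic field gives the bound on $\langle m\rangle_\beta$, which vanishes when $\eps_\up=\eps_\dn$. The lower bound follows from $\Sigma\ge\Sigma_0$ and (\ref{free}).

Finally, let $U\ge2$. By Remark \ref{rem:alpha}, the right hand side of (\ref{crit}) is less than $1/8$ if $\log\ell=C'U^2\log U$, with a large absolute constant $C'$. This gives the bound on $C_1$ stated in Sect.~\ref{sec:results}.\hfill$\Box$

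\subsection{Proof of Theorem \ref{thm:gs}}

Let $\mathcal Z_T=\langle\Omega;e^{-TH}\Omega\rangle$. Let $\mu$ be the spectral measure of $H$ in $\Omega$, and let $E'=\inf\operatorname{supp}\mu$. We show that $\mu$ has an atom at $E'$, and then that $E'=E$. For the first step we use the ratio $\mathcal Z_T^2/\mathcal Z_{2T}$, as in \cite{LMS}.

Take $\beta>4T$. On the ladder, let $w=\lambda$ on $[-T,0)$, $w=\lambda'$ on $[0,T)$, and $w=0$ elsewhere, where $0\le\lambda,\lambda'\le u$. Let $f(\lambda,\lambda')$ be the logarithm of the expectation of the weight (\ref{ladder}). Then $\partial_\lambda\partial_{\lambda'}f$ is $\delta^2$ times the sum of the covariances of $s_x\tilde s_x$ and $s_y\tilde s_y$, with $\delta x\in[-T,0)$ and $\delta y\in[0,T)$. By (I2), each covariance is at most
$$\E[s_xs_y]^2+\E[s_x\tilde s_y]^2\le\E[s_x(s_y+\tilde s_y)]^2 .$$
By (I1), this increases when $w$ is replaced by $u$.

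Integrate over $\lambda,\lambda'\in[0,u]$. Let $M\to\infty$ and then $\beta\to\infty$. Proposition \ref{prop:unif} gives
$$\log\mathcal Z_{2T}-2\log\mathcal Z_T\le u^2\int_0^\infty\!\!\int_0^\infty\frac{C_2^2\,dt\,dt'}{(1+(t+t')^2)^2}=\frac{u^2C_2^2}2 .$$
Put $c_0=e^{-u^2C_2^2/2}$ and $z_T=e^{TE'}\mathcal Z_T$. We have shown that $z_{2T}/c_0\le(z_T/c_0)^2$. If $z_T<c_0$ for some $T$, then $z_{2^jT}$ decays exponentially in $2^j$. This is impossible, since $E'\in\operatorname{supp}\mu$. Hence
$$\mu(\{E'\})=\lim_{T\to\infty}z_T\ge c_0 .$$

It remains to prove that $E'=E$. Consider the vectors
$$\Phi=e^{-t_1H_0}\gamma_1\cdots e^{-t_jH_0}\gamma_j\,\Omega,\qquad t_i\ge0,$$
where each $\gamma_i$ is one of the operators $d_\sigma+d_\sigma^*$, $i(d_\sigma^*-d_\sigma)$. Their closed span is invariant under $d_\sigma$, $d_\sigma^*$ and $e^{-tH_0}$. It is therefore invariant under $e^{itH_0}$, and under $a_\sigma(e^{ith}\phi)$ and its adjoint. Since $\phi$ is cyclic for $h$, this span is all of $\mathcal F$. So it suffices to prove
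\begin{equation}\label{dom}
\langle\Phi;e^{-TH}\Phi\rangle\le\mathcal Z_T .
\end{equation}

By Sect.~\ref{ssec:model}, we may take $\nu$ finitely supported, without atom at $0$. Use the representation (\ref{four}), with the constant chosen so that $H_0\Omega=0$. In the basis where all $Z_j^{(i)}$ are diagonal, $e^{-TH}$ and $e^{-tH_0}$ have nonnegative entries. By the Perron--Frobenius theorem, $\Omega$ can be taken positive, and it is fixed by each $\Pi^{(i)}$.

By Lemma \ref{lem:jw}, each $\gamma_i$ is, up to a phase, a product of operators $Z^{(l)}$ and $\Pi^{(l)}$. Therefore $|\Phi|\le\Omega$ componentwise, and (\ref{dom}) follows.\hfill$\Box$

\subsection{Proof of Proposition \ref{prop:unit}}

Write $H'=H-E$, $a=a_\up$, $d=d_\up$ and $R=Ud\,(n_\dn-\half)$. For $f\in\mathcal D(h)$,
\begin{equation}\label{comm}
[a(f),H]=a(hf)+\langle f;\phi\rangle R .
\end{equation}
The second quantization of the reflection $\eps\to-\eps$ fixes $\Omega$, commutes with $H$, and maps $d_\sigma$ to $d_\sigma^*$. It therefore fixes $\Psi$. It follows that $\langle\Psi;n_\dn\Psi\rangle=\half$, and that $R\Psi$ and $R^*\Psi$ have the same spectral measure $\varpi$ for $H'$.

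We first show that the existence of $\Psi$ imposes an infrared condition on $\varpi$. Let $f$ be bounded, with compact support in $(0,\infty)$. Differentiate $e^{-tH'}a(e^{-th}f)\Psi$ using (\ref{comm}), and integrate over $t>0$. This gives the pullthrough formula
$$a(f)\Psi=-\int\nu(d\eps)\,\bar f(\eps)\,(H'+\eps)^{-1}R\Psi .$$
Take $f_\omega=\omega^{-1/2}1_{[\omega,2\omega]}$ with $0<\omega\le1$. The density of $\nu$ is bounded below on $[0,2]$, so
$$\|a(f_\omega)\Psi\|^2\ge c\,\varpi([0,\omega])/\omega .$$
On the other hand, $f_\omega$ is bounded in $\mathfrak h$ and tends weakly to $0$ as $\omega\to0$. So $a(f_\omega)=c_\up(f_\omega)$ tends strongly to $0$ on $\mathcal F$. Hence
\begin{equation}\label{ircond}
\varpi([0,\omega])=o(\omega).
\end{equation}

Next, for bounded $A,B$, set
$$(A,B)_z=\langle\Psi;A(z-H')^{-1}B\Psi\rangle+\langle\Psi;B(z+H')^{-1}A\Psi\rangle .$$
Whenever the commutators are bounded,
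$$z(A,B)_z-\langle\Psi;(AB+BA)\Psi\rangle=([A,H],B)_z=(A,[H,B])_z .$$
Use the first equality with $A=a((\bar z-h)^{-1}\phi)$ and $B=d^*$. By (\ref{comm}), it gives $\mathcal G(z)=F(z)+F(z)(R,d^*)_z$.

Use the second with $A=R$ and $B=a^*((z-h)^{-1}\phi)$. The anticommutator is $UF(z)(n_\dn-\half)$, whose expectation vanishes. So $(R,d^*)_z=F(z)(R,R^*)_z$. Altogether,
$$\mathcal G(i\omega)=F(i\omega)-2iF(i\omega)^2\int\frac{\omega\,\varpi(d\lambda)}{\omega^2+\lambda^2}.$$
By (\ref{ircond}), the integral tends to $0$ as $\omega\downarrow0$. Since $F(i\omega)\to-i$, the proposition follows.\hfill$\Box$

\section{A classical interpretation of the screening}\label{sec:class}

This section is heuristic, and it is not used in the proofs.

By (\ref{minor}), the coupling between two spins at distance $r$ on one leg of the ladder is close to $1/(4r^2)$ when $1\ll r\ll M$. A large $U$ tends to lock the two legs together. The result is a single chain with coupling $1/(2r^2)$.

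A local moment would be a spontaneous magnetization $M_0$ of this chain. For a chain whose coupling behaves like $b/r^2$, it is proved in \cite{ACCN} that either $M_0=0$ or $2bM_0^2\ge1$. The locked ladder has $2b=1$, so it lies exactly at the threshold and could order only with $M_0=1$. For finite $U$, charge fluctuations force $M_0<1$, and order is excluded. The margin closes as $U\to\infty$, which is why screening sets in only at very low temperature.

In the quantum language, a frozen spin would scatter the two kinds of electrons differently. Reversing it would create infinitely many soft particle-hole pairs, as in the divergence of (\ref{IR}). In the models of \cite{Br,DG}, such a divergence removes the ground state from the Fock space. Here it removes the local moment, and the screened system has a ground state in $\mathcal F$.

\end{document}
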